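\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\title{Unbounded Outer Billiards Orbits Near the Square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \medskip}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\sgn{\operatorname{sgn}}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Background}

Let $Q$ be a convex polygon. The outer billiards map $T$ reflects a point
$z\notin Q$ in the vertex $v$ for which $Q$ is on the right of the ray from
$z$ through $v$. By an {\it orbit\/} we mean one that is defined for all
positive and negative times. Neumann [{\bf N}] and Moser [{\bf M}] raised the
question of whether outer billiards orbits can be unbounded.

All orbits are bounded for quasirational polygons
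([{\bf VS}], [{\bf Ko}], [{\bf GS}]) and for trapezoids [{\bf G}].
Schwartz found unbounded orbits for the Penrose kite [{\bf S1}], and then for
every irrational kite [{\bf S2}]. For tables that are not polygons, see
[{\bf DF}] and [{\bf So}]. Schwartz developed the pinwheel map [{\bf S3}] as a
tool for general polygons, and he conjectures that almost every convex polygon
has an unbounded orbit [{\bf S4}]. In the published literature known to us,
kites are still the only polygonal examples.

Up to affine equivalence, the convex quadrilaterals form a surface. The kites
form one curve in it, ending at the square. We show that unbounded orbits occur
in {\it every\/} rational direction from the square, and that they attain the
largest possible growth exponent. We also treat a larger family of resonant
quadrilaterals. These have no invariant family of lines, unlike the kites, and
every one of their orbits is periodic or unbounded in both directions.

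We do not prove Schwartz's conjecture. Our quadrilaterals lie on countably many
curves, and the proofs use this.

\subsection{The Main Results}

A convex quadrilateral without parallel sides is affinely equivalent to some
$Q(s,t)$, with vertices
$$a=(0,0);\quad b=(\tfrac12,0);\quad c=(\tfrac s2,\tfrac t2);\quad
d=(0,\tfrac12);\qquad 0<s,t<1<s+t.$$
(Let $abd$ be the largest triangle spanned by the vertices.) The square is the
limit point $(1,1)$, and the kites are given by $s=t$. Put
$$\alpha=\frac{1-s}{t};\qquad \gamma=\frac{1-t}{s};\qquad
\epsilon=\max(\alpha,\gamma).$$

\begin{theorem}[Erratic Orbits]
\label{erratic}
Let $p,q$ be any coprime positive integers. For a dense $G_\delta$ set of $u$
in the interval $0<u<1/(50(p+q)^2)$, the quadrilateral $Q(1-pu,1-qu)$ has
uncountably many orbits with the following properties. In each time direction
the orbit accumulates at a vertex, and
$$\limsup_{k\to\infty}\frac{\log|T^{k}z|}{\log k}=
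\limsup_{k\to\infty}\frac{\log|T^{-k}z|}{\log k}=\frac12.$$
\end{theorem}

The parameter set is explicit; see \S\ref{baire}. The exponent cannot be
improved, because every orbit satisfies $|T^kz|=O(\sqrt{|k|})$.

The second result needs no approximation condition. It applies under either of
two hypotheses. Here $\epsilon_0<1/100$ is a small absolute constant.
\begin{itemize}
\item[(P)] $(s,t)=(1-pu,1-qu)$, with $p,q$ as above and $u$ any irrational
number in the above interval.
\item[(R)] The numbers $1,s,t$ are rationally independent, and
$h_1\alpha+h_2\gamma+h_3\alpha\gamma=0$ for a nonzero integer vector $h$ with
$\epsilon\max|h_i|<\epsilon_0$.
\end{itemize}
Call $Q$ {\it unstable\/} if it has a vertex such that the forward orbits
starting in any given neighborhood of that vertex reach arbitrarily far. An
unstable polygon has no bounded invariant neighborhood.

\begin{theorem}[Dichotomy]
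\label{dichotomy}
Under (P) or (R), the quadrilateral $Q(s,t)$ is unstable. Under (R), every
orbit is periodic or unbounded in both directions. Under (P) with $q$ odd, the
same holds for every orbit on the invariant lines $qX-pY\in\Z+\frac12$.
\end{theorem}

These theorems are named after their models for kites in [{\bf S2}]. Our method
also gives a sharp rate for the kites themselves.

\begin{theorem}
\label{kite}
For every irrational kite there is a disk $B$ such that
$\sup_{z\in B}|T^kz|$ is comparable to $\sqrt k$ as $k\to\infty$.
\end{theorem}

\subsection{Corollaries}

\begin{corollary}
Every quadrilateral $Q(s,t)$ at distance $\sigma$ from the square is within
$O(\sigma^2)$ of one with uncountably many unbounded orbits.
\end{corollary}

\startproof
Take $\sigma=2-s-t$ small and $M=\lfloor 1/(100\sigma)\rfloor$. Choose
$0<p<M$ with $p/M$ within $1/M$ of $(1-s)/\sigma$. Apply Theorem \ref{erratic}
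to $(p,M-p)$, reduced to lowest terms.
\endproof

\begin{corollary}
Use the coordinates $(A,G)=(1/\alpha,1/\gamma)$. On every rational line of
positive slope, all points sufficiently far out are unstable, except possibly
those for which $A$ is rational or quadratic.
\end{corollary}

\startproof
The relation in (R) is the equation $h_1G+h_2A+h_3=0$. The vector $(1,s,t)$ is
proportional to $(AG-1,AG-G,AG-A)$. If the line passes through $(1,1)$, then
$(1-s)/(1-t)$ is a fixed rational and (P) eventually holds. Otherwise the three
entries are linearly independent quadratic polynomials in $A$, and (R)
eventually holds.
\endproof

\subsection{Outline of the Paper}

In \S2 we write the pinwheel map as a three-term recurrence, and we reduce
Theorems \ref{erratic} and \ref{dichotomy} to three statements about it. In \S3
we show that the recurrence has a wall which can be crossed in only one
direction. In \S4 we construct an exactly conserved height function. In \S5 we
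combine these with rational approximation. In \S6 we prove Theorem \ref{kite}.

The plan of using walls, doors and rational approximants comes from Schwartz's
Hexagrid Theorem for kites [{\bf S2}]. The roof in \S5 is a one-way version of
the necklace barrier of [{\bf VS}], [{\bf Ko}] and [{\bf GS}]. The height
function is analogous to the one in corner percolation [{\bf P}]. The proofs
below are self-contained and use no computer.

\section{The Proof in Outline}

\subsection{The Pinwheel Map}

Let $X,Y$ be the coordinate functions and let $\tau=1-\alpha\gamma$. Then
$s=(1-\alpha)/\tau$ and $t=(1-\gamma)/\tau$. Put $\ell_1=X+\alpha Y$ and
$\ell_2=\gamma X+Y$. The pinwheel strips and vectors of [{\bf S3}] are
$$\begin{array}{llll}
\Sigma_1=\{|\ell_1|<\frac12\},&\Sigma_2=\{|\ell_2|<\frac12\},&
\Sigma_3=\{0<Y<1\},&\Sigma_4=\{0<X<1\},\\[3pt]
V_1=(1,0),&V_2=(s,t),&V_3=(0,1),&V_4=(-1,1).
\end{array}$$
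Let $M_k(z)$ be the point of $z+\Z V_k$ in $\Sigma_k$. Let $R_b$ be the
reflection in $b$, and put $F=R_bM_4M_3M_2M_1$. For $z\in\Sigma_4$, let
$\pi(z)=z$ if $X(z)\le\frac12$, and $\pi(z)=R_bz$ otherwise.

The next lemma is the form of the Pinwheel Theorem that we need. Its proof
resembles Boyland's description of outer billiards as an impact oscillator
[{\bf B}].

\begin{lemma}
\label{pinwheel}
Suppose that $\pi(z_0)$ lies on an orbit, and let $z_r=F^rz_0$. Then the points
$\pi(z_r)$ lie in order on that orbit. The passage from $\pi(z_r)$ to
$\pi(z_{r+1})$ takes a number of reflections comparable to $1+|z_r|$, and stays
within $O(1+|z_r|)$ of the origin.
\end{lemma}

\startproof
Move a functional $\ell$ along the polygonal path $X,\ell_1,\ell_2,Y,-X$. On
the four legs, its extreme values on $Q$ occur at the ends of $ab$, $ac$, $ad$,
$bd$ respectively. Start with $w=\pi(z_0)$, and hold $w$ fixed while
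$\ell(w)\in\ell(Q)$. When $\ell(w)$ is about to leave $\ell(Q)$, reflect $w$ in
the corresponding extreme vertex. The level line of $\ell$ through $w$ turns
counterclockwise, so this reflection is $T$. After the reflection the line
turns back into $Q$.

On leg $k$ the point stays in one orbit of the group generated by the two
relevant reflections. The translations in this group are $\Z V_k$. The point
ends the leg in the half of $\Sigma_k$ that contains $Q$, which is a
fundamental domain for the group. The two halves of $\Sigma_k$ are exchanged by
reflection in $a,a,d,b$ for $k=1,2,3,4$. This reflection belongs to the groups
of leg $k$ and of the cyclically next leg. By induction, $M_k\cdots M_1z_0$ is
$w$ or its image under this reflection.

The number of reflections on leg $k$ is twice the number of copies of $V_k$
used, up to a bounded error. The number of copies is $O(1+|z_0|)$, and for
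$k=2$ it is $\tau|Y(z_0)|+O(1)$. The estimates follow.
\endproof

\subsection{The Recurrence}

Write $[y]$ for the point of $\Z$ nearest to $y$, and $\langle y\rangle$ for
the point of $\Z+\frac12$ nearest to $y$. Fix a {\it type\/} $v\in\{a,b\}$ and
an {\it offset\/} $\xi\in\R^2$. Put $\xi_r=(-1)^r\xi$. We use integer
{\it states\/} $(N_r,j_r)$ such that
\begin{equation}
\label{state}
z_r\equiv v+\xi_r+(0,j_r)+N_r(s,t)\pmod{\Z V_1}.
\end{equation}

Consider type $b$. We have $M_1z_r=\xi_r+(-i_r,j_r)+N_r(s,t)$ with
$i_r\in\Z+\frac12$. The map $M_2$ replaces $N_r$ by $-N_{r+1}$. The map $M_3$
replaces the entry $j_r$ by $\langle tN_{r+1}+Y(\xi_{r+1})\rangle+\frac12$. The
map $M_4$ replaces the entry $-i_r$ by $[sN_{r+1}+X(\xi_{r+1})]+\frac12$ and
keeps the sum of the two entries fixed. Setting
$(x_{3r},x_{3r+1},x_{3r+2})=(N_r,j_r,i_r)$, we get
\begin{equation}
\label{rec}
x_{k+1}=x_{k-1}+g_k(x_k),
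\end{equation}
where
\begin{align*}
g_{3r}(x)&=[sx+X(\xi_r)]-\langle tx+Y(\xi_r)\rangle,\\
g_{3r+1}(x)&=\langle\alpha x+\ell_1(\xi_r)\rangle,\\
g_{3r+2}(x)&=-[\gamma x-\ell_2(\xi_r)].
\end{align*}
For type $a$ we have $i_r\in\Z$, the $s$-term has angle brackets, and the
$\alpha$-term has square brackets. For both types,
\begin{equation}
\label{odd}
g_{k+3}(x)=-g_k(-x);\qquad N_r+N_{r+1}=\tau Y(z_r)+O(1).
\end{equation}

We also allow one-sided offsets $\xi+0^+\omega$, with $\omega$ not parallel to
a side. Ties in the roundings are then broken as they are for $\xi+\eta\omega$
with small $\eta>0$. The solutions describe {\it one-sided orbits\/}. Each
finite piece of a one-sided orbit is a limit of pieces of orbits.

Let $\lambda=(-i^*,j^*)+N^*(s,t)$, with $N^*,j^*,i^*\in\Z$. To
{\it recenter by\/} $\lambda$, we add $\lambda$ to the offset and subtract
$(-1)^r(N^*,j^*,i^*)$ from $(N_r,j_r,i_r)$. The points $z_r$ do not change.

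The numbers $\hat x_k$ given by $(N_r,\ j_r+Y(\xi_r),\ i_r-X(\xi_r))$ satisfy
$$\hat x_{k+1}=\hat x_{k-1}+\mu_k\hat x_k+e_k;\qquad
(\mu_0,\mu_1,\mu_2)=(s-t,\alpha,-\gamma).$$
Here $\mu_k$ has period $3$, $|\mu_k|\le\epsilon$, and $e_k$ is the total
rounding error in $g_k$. The homogeneous equation has the solutions
$(\tau,1+\gamma,1+\alpha)$ and $(-1)^r(1,-t,s)$, so all its solutions have
period $6$. Hence
\begin{equation}
\label{step}
x_{k+6}-x_k=e_{k+1}+e_{k+3}+e_{k+5}
-\mu_{k+1}e_{k+2}+\mu_{k+1}\mu_{k+2}e_{k+3}+\mu_{k+2}e_{k+4}.
\end{equation}
In particular $z_{r+2}-z_r$ is uniformly bounded. By Lemma \ref{pinwheel},
$|T^kz|=O(\sqrt{|k|})$, uniformly for $z$ in a bounded set.

Until \S6 we assume (P) or (R). Then $s,t,\alpha,\gamma$ are irrational and
$\epsilon<1/100$. The sum $e_{k+1}+e_{k+3}+e_{k+5}$ consists of four rounding
errors, each at most $\frac12$ in size. So (\ref{step}) gives
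$|x_{k+6}-x_k|\le2$.

\subsection{Three Technical Results}

Define
$$E_k=(-1)^k(x_k-x_{k+3});\qquad (K_r,J_r,I_r)=(E_{3r},E_{3r+1},E_{3r+2}).$$
Then
\begin{equation}
\label{Estep}
E_{k+3}-E_k=(-1)^k(x_{k+6}-x_k).
\end{equation}
Recentering subtracts $2N^*$ from $K$. Shifting the time $r$ by one changes the
signs of $\xi$ and $K$. We say that a solution is {\it on the right\/} at time
$r$ if $K_r>0$, or if $K_r=0$ and $J_r\ge0$.

The {\it vertex offset\/} is $0^+\omega$. Here $X(\omega),Y(\omega)>0$ for type
$b$, and $X(\omega)<0<Y(\omega)$ for type $a$. Under (P) we take
$\omega=(p,q)$. The {\it vertex solution\/} has this offset and
$N_0=j_0=0$. Its terms $x_{-3},\dots,x_4$ are
\begin{equation}
\label{start}
1,0,\tfrac12,0,0,\tfrac12,0,1\quad(\hbox{type }b);\qquad
1,0,1,0,0,0,0,1\quad(\hbox{type }a).
\end{equation}
It is on the right at time $0$ but not at time $-1$. It describes a one-sided
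orbit starting at $v$, which we call the {\it vertex orbit\/}.

Exchanging $s$ and $t$ reflects the quadrilateral and reverses time. Our
conclusions will hold in both time directions, so we may make this exchange.

\begin{theorem}[Wall]
\label{wall}
After possibly exchanging $s$ and $t$, there is a type for which a solution
with the vertex offset, once on the right, stays on the right. Under (P) this
holds for type $b$ whenever $q$ is odd.
\end{theorem}

By (\ref{start}), the vertex solution is therefore not periodic. The recurrence
is invertible, so its states at even times are all distinct.

For the next two results assume (P), with $q$ odd and type $b$. Let $m$ be
even, and let $n$ be odd and large in terms of $p,q$. Put
$w(\eta)=b-\eta(p,q)$, so that the vertex orbit starts at $w(0^+)$.

\begin{theorem}[Return]
\label{return}
If $0<m/n-u<n^{-4}$, the forward vertex orbit contains the one-sided point
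$w(\eta^+)$, where $\eta=m-nu$.
\end{theorem}

\begin{theorem}[Growth]
\label{growth}
Suppose $|u-m/n|<n^{-M}$ with $M\ge4$. Then the vertex orbit reaches distance
$n^{M-2}$ within $O(n^{2M-3})$ reflections. This happens forwards if $u>m/n$,
and backwards if $u<m/n$.
\end{theorem}

\subsection{Proof of Theorem \ref{dichotomy}}

Let $\Gamma$ be the closure of $\Z^2+\Z(s,t)$. Under (R) it is the plane. Under
(P) it is the set $qX-pY\in\Z$. The orbits in the theorem are those in the
invariant set $v+\Gamma$. They are described by solutions with offsets in
$\Gamma$.

Consider such a solution, or the vertex solution. Suppose that it is not
periodic but that $z_r$ is bounded for $r\ge0$. Then $N_r+N_{r+1}$ and
$j_r+tN_r$ are bounded. The states of a given parity are distinct, so
$|K_r|\to\infty$. Since $|K_{r+1}-K_r|\le2$, the sign of $K_r$ is eventually
constant. After a time shift we may assume $K_r\to-\infty$.

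By Kronecker's theorem we can recenter, with $N^*\to-\infty$, so that the new
offsets tend to $0$ within the open quadrant of $\omega$. Each recentered
solution starts on the right and later leaves it. When it leaves, $|K_r|\le2$
and $z_r$ is bounded. So the nearby terms $x_k$ lie in a finite set independent
of the recentering. For the offset $0$, ties occur only at $x=0$, and the
quadrant determines how they are broken. Hence on our finite set the functions
$g_k$ eventually agree with those of the vertex offset. This contradicts
Theorem \ref{wall}.

If instead $z_r$ is bounded for $r\le0$, arrange that $K_r\to+\infty$ as
$r\to-\infty$, and take $N^*\to+\infty$. We get the same contradiction. This
proves the dichotomy. It also shows that the vertex orbit is unbounded in both
directions, so $Q$ is unstable.
\endproof

\subsection{Proof of Theorem \ref{erratic}}
\label{baire}

Assume that $q$ is odd. Consider the irrationals $u$ such that, for each $M$,
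there are infinitely many fractions on each side of $u$ with $m$ even, $n$ odd
and $|u-m/n|<n^{-M}$. They form a dense $G_\delta$ set. Fix such a $u$.

Let $\mathcal O$ be the set of $\eta\in[0,\frac1{4p})$ such that $w(\eta^+)$ is
on the forward vertex orbit. By Theorem \ref{return}, $\mathcal O$ contains
arbitrarily small positive numbers. If $T^kw(0^+)=w(\eta^+)$, then
$T^kw(\theta)=w(\eta+\theta)$ for all small $\theta>0$. So every point of
$\mathcal O$ is a limit from the right of points of $\mathcal O$. The closure
$C$ of $\mathcal O$ is therefore perfect.

Let $C_M$ be the set of $\eta\in C$ with the following property. For each
choice of sign, some well-defined iterate $T^{\pm k}w(\eta)$ with $k\ge0$ is at
distance less than $1/M$ from $b$, and some well-defined iterate with $k>M$ has
norm greater than $k^{1/2-1/M}$. The set $C_M$ is open in $C$.

For $\eta\in\mathcal O$, the one-sided point $w(\eta^+)$ has this property. Its
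backward orbit passes through $b$, and Theorems \ref{return} and \ref{growth}
supply the other iterates. So $C_M$ contains all points of $C$ slightly to the
right of $\eta$. Hence $C_M$ is dense in $C$.

By Baire's theorem $\bigcap C_M$ is uncountable. The line $w(\R)$ is not
parallel to a side, so only countably many of its points fail to have a
well-defined orbit. The remaining points of $\bigcap C_M$ give the required
orbits.
\endproof

\section{The Wall}

\subsection{Short Steps}

Call step $k$ {\it short\/} if $|x_{k+6}-x_k|\le1$. If it is not short, then
(\ref{step}) gives $|e_{k+1}+e_{k+3}+e_{k+5}|\ge2-3\epsilon$. So {\it each of
the four roundings at the indices $k+1,k+3,k+5$ is within $3\epsilon$ of a
tie\/}. Our hypotheses serve to rule this out.

\begin{lemma}
\label{shortP}
Assume (P), with $q$ odd and type $b$. If the offset is parallel to $(p,q)$,
then all steps are short.
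\end{lemma}

\startproof
Let $y_s=sN_r+X(\xi_r)$ and $y_t=tN_r+Y(\xi_r)$. Then
$qy_s-py_t=(q-p)N_r$ is an integer. A step that is not short would put $y_s$
within $3\epsilon$ of $\Z+\frac12$ and $y_t$ within $3\epsilon$ of $\Z$, for
some $r$. This is impossible, since $q$ is odd and $3\epsilon(p+q)<\frac12$.
\endproof

One of the indices $k,k+3$ is even and the other is odd. Write $x^e,x^o$ for
the corresponding terms and $g^e,g^o$ for the corresponding functions. Thus
$E_k=x^e-x^o$, and (\ref{rec}) gives
\begin{equation}
\label{Erec}
E_{k+1}-E_{k-1}=g^o(x^o)-g^e(x^e).
\end{equation}
If $|\xi|\le1/10$, it follows that
\begin{equation}
\label{crude}
|I_r-K_r|\le1.3+\epsilon|J_r|;\qquad |K_{r+1}-J_r|\le1.3+\epsilon|I_r|.
\end{equation}

\begin{lemma}
\label{shortR}
Assume (R). After possibly exchanging $s$ and $t$, there is a type such that,
for the vertex offset, steps $3r$ and $3r+1$ are short whenever $|K_r|\le2$.
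\end{lemma}

\startproof
All constants in this proof are absolute. Rewrite the relation in (R) as
$$n_1(\alpha+\alpha\gamma)+n_2(\alpha-\alpha\gamma)+n_3(\gamma-\alpha\gamma)=0.$$
Here $(n_1,n_2,n_3)$ is a primitive integer vector proportional to
$(h_1+h_2+h_3,\ h_1-h_2-h_3,\ 2h_2)$. Exchanging $s$ and $t$ replaces it by
$(n_1,\ n_3-n_1,\ n_2+n_1)$. So we may assume that $n_1$ or $n_2$ is odd. Use
type $a$ if $n_1$ is odd, and type $b$ otherwise.

Suppose $|K_r|\le2$. By (\ref{Estep}) and (\ref{crude}), the nearby $E_k$ are
bounded. Any nearby terms $N,j,i$ of the three kinds therefore satisfy
$i=N+\alpha j+O(1)$ and $N=j-\gamma i+O(1)$. So $j=(1+\gamma)N/\tau+O(1)$.
Since $\tau(1-s)=\alpha-\alpha\gamma$ and $\tau(1-t)=\gamma-\alpha\gamma$, we
get
$$n_1\alpha j+n_2(1-s)N+n_3(1-t)N=O(\epsilon_0).$$

If one of our steps is not short, then for some nearby $N,j$ the triple
$(\alpha j,sN,tN)$ is within $3\epsilon$, mod $1$, of $(\frac12,0,0)$ for type
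$a$, or of $(0,\frac12,0)$ for type $b$. The left side above is then within
$O(\epsilon_0)$ of $\Z+\frac12$. For small $\epsilon_0$ this is a
contradiction.
\endproof

\subsection{The Crossing Lemma}

Let $\delta_k=g^o-g^e$. This function depends only on $k$ mod $3$, and it is
even by (\ref{odd}). Call an offset with $|\xi|\le1/10$ {\it one-way\/} on
$[-L,L]$ if $\delta_0,\delta_1\ge0$ and $\delta_2=0$ there. A {\it door\/} for
$N$ is a point where $\delta_0>0$. A door for $j$ is a point where
$\delta_1>0$.

\begin{lemma}[Crossing]
\label{crossing}
Suppose the offset is one-way on an interval containing
$x_{3r},\dots,x_{3r+7}$, and steps $3r$ and $3r+1$ are short. A solution on the
right at time $r$ is on the right at time $r+1$. If it is on the right at time
$r+1$ but not at time $r$, then $K_r=-1$, $K_{r+1}=0$, and one of the following
holds.
\begin{itemize}
\item[(A)] $J_r=I_r=0$, and $j_{r+1}$ is a door.
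\item[(B)] $I_r<0$, and $N_{r+1}$ is a door.
\end{itemize}
\end{lemma}

\startproof
Drop the index $r$, and use primes for time $r+1$. We have $|K'-K|\le1$ and
$|J'-J|\le1$, so we may assume that $K$ or $K'$ is $0$. Write
$$I=K+c_1;\qquad K'=J+c_2;\qquad J'=I+c_3.$$
By (\ref{crude}), $|c_1|,|c_2|\le1$. By (\ref{Erec}), $c_1=\delta_1(j')\ge0$ if
$J=0$, and $c_3=\delta_0(N')\ge0$ if $K'=0$. Since $\delta_2=0$ and $g_2$ is
nonincreasing, $c_2\in\{0,\sgn I\}$. There are five cases.

\begin{enumerate}
\item Suppose $K=1$ and $K'=0$. Then $J'\ge I\ge0$.
\item Suppose $K=J=0$. Then $I\ge0$, so $K'\ge0$. If $K'=0$, then
$J'\ge I\ge0$.
\item Suppose $K=0$ and $J>0$. Then $K'\ge0$ and $J'\ge0$.
\item Suppose $K=0$ and $J<0$. If $K'\ge0$, then $c_2=1$ and $K'=0$. So
$J'\ge I>0$, contradicting $|J'-J|\le1$. Hence $K'<0$.
\item Suppose $K=-1$, $K'=0$ and $J'\ge0$. Then $I\le0$. If $I=0$, then
$c_2=0$, $J=0$ and $c_1=1$, which is (A). If $I<0$, then $c_3>0$, which is (B).
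\end{enumerate}
Cases 1--3 give the first claim, and Cases 4--5 give the second.
\endproof

\noindent
{\bf Proof of Theorem \ref{wall}:}
Since $s,t,\alpha,\gamma$ are irrational, for the vertex offset each $\delta_k$
vanishes away from $0$, and $\delta_2=0$. The pair $(\delta_0(0),\delta_1(0))$
is $(1,1)$ for type $b$ and $(2,0)$ for type $a$. So the offset is one-way
everywhere. If $K_r\ge3$, then $K_{r+1}>0$. If $0\le K_r\le2$, combine the
Crossing Lemma with Lemma \ref{shortP} or Lemma \ref{shortR}.
\endproof

\section{The Height Function}

In this chapter and the next we assume (P), with $q$ odd and type $b$. All
offsets are parallel to $(p,q)$, so all steps are short.

\subsection{Conservation}

For each $k$ mod $3$, choose a function $G^e$ with
$G^e(x+1)-G^e(x)=g^e(x)+g^e(x+1)$. Put $G^o(x)=G^e(-x)$. By (\ref{odd}), both
pairs $(G^e,g^e)$ and $(G^o,g^o)$ obey the trapezoid rule
\begin{equation}
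\label{trap}
G(x')-G(x)=(x'-x)\big(g(x)+g(x')\big)\qquad\hbox{if }|x'-x|\le1.
\end{equation}
Define
\begin{align*}
\rho_k&=G^e(x^e)-G^o(x^o)-E_k\big(g^e(x^e)+g^o(x^o)\big),\\
H&=\rho_k+\rho_{k+1}+\rho_{k+2}+(-1)^k(E_{k-1}E_{k+3}-E_kE_{k+2}).
\end{align*}
The additive constants in the $G^e$ cancel. We call $H$ the {\it height\/} of
the solution.

\begin{lemma}
\label{height}
The height does not depend on $k$, and recentering does not change it.
\end{lemma}

\startproof
Let $\phi=g_k(x_k)$, $\psi=g_{k+3}(x_{k+3})$ and $\phi'=g_k(x_{k+6})$. Step $k$
is short, so (\ref{Estep}) and (\ref{trap}) give
\begin{align*}
\rho_{k+3}-\rho_k
&=(E_{k+3}-E_k)(\phi+\phi')-E_{k+3}(\phi'+\psi)+E_k(\phi+\psi)\\
&=E_k(\psi-\phi')-E_{k+3}(\psi-\phi)\\
&=(-1)^k\big(E_k(E_{k+4}-E_{k+2})-E_{k+3}(E_{k+1}-E_{k-1})\big).
\end{align*}
The last line uses (\ref{Erec}). When $k$ increases by one, the quadratic part
of $H$ changes by the opposite amount.

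Recentering subtracts $(-1)^k\chi_k$ from $x_k$, where $\chi_k$ has period $3$.
So it subtracts $2\chi_k$ from $E_k$, and it fixes $S_k=x_k+x_{k+3}$. For the
new $G^e$ we may take $G^e(x+\chi_k)+2(\chi_{k+1}-\chi_{k-1})x$. Since
$g^e(x^e)+g^o(x^o)=S_{k+1}-S_{k-1}$, the number $\rho_k$ increases by
$$2(\chi_{k+1}-\chi_{k-1})S_k+2\chi_k(S_{k+1}-S_{k-1}).$$
The sum of three consecutive increases telescopes to
$2\chi_{k-1}(S_{k+3}-S_k)+2\chi_k(S_{k+2}-S_{k-1})$. By (\ref{Estep}) this is
$$2(-1)^k\big(\chi_{k-1}(E_{k+3}-E_k)-\chi_k(E_{k+2}-E_{k-1})\big).$$
Again the quadratic part changes by the opposite amount.
\endproof

\subsection{The Height at a Door}

Suppose the offset is one-way on $[-L,L]$ and
$\delta_0,\delta_1\in\{0,1\}$ there. Put $\Delta_k(y)=\sum\sgn(y-z)$, summed
over the doors $z\in[-L,L]$ of the kind $k$. The functions $G^e-G^o$ and
$-\Delta_k$ are odd and have the same increments, so they agree. With
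(\ref{trap}), this gives
\begin{equation}
\label{rho}
\rho_k=-\Delta_k\Big(\frac{x^e+x^o}2\Big)\qquad
\hbox{if }|E_k|\le1\hbox{ and }|x^e|,|x^o|\le L.
\end{equation}
For the vertex solution, (\ref{start}) gives
$(E_{-3},\dots,E_1)=(-1,0,0,0,1)$ and $\rho_{-2}=\rho_{-1}=\rho_0=0$. Hence
{\it the vertex solution has height\/} $-1$.

\begin{lemma}
\label{lowdoor}
Suppose also that $0$ is a door for both $N$ and $j$, and that all other doors
have absolute value at least $100$. Suppose a solution of height $-1$ arrives
on the right at time $r+1$, with $x_{3r},\dots,x_{3r+9}\in[-L,L]$. Then
$N_{r+1}=j_{r+1}=0$.
\end{lemma}

\startproof
Put $(N,j)=(N_{r+1},j_{r+1})$ and apply the Crossing Lemma. In case (A) take
$k=3r+1$. In case (B) we must have $I_r=-1$ and $J_{r+1}=0$, because
$\delta_0\le1$, and we take $k=3r+3$. In both cases
$$E_{k-1}=-1;\qquad E_k=E_{k+1}=0;\qquad E_{k+2},E_{k+3}\in\{0,1\}.$$
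Since $\Delta_2=0$, equation (\ref{rho}) gives
$|H+\Delta_0(N)+\Delta_1(j)|\le1$.

Since $N_{r+2}=N$, the recurrence gives $|N-j|\le0.7+(|N|+|j|)/100$. One of
$N,j$ is a door. If that door is not $0$, then $N$ and $j$ are nonzero and have
the same sign. The doors are symmetric about $0$ and include $0$. So
$|\Delta|\ge2$ at the door, and $|\Delta|\ge1$ at the other number. This forces
$|H|\ge2$, which is false. The door is therefore $0$, and then $N=j=0$.
\endproof

\section{Rational Approximation}

\subsection{Nearby Walls}

Let $u_0=m/n$, with $m$ even and $n$ odd and large. Let
$s_0,t_0,\alpha_0,\gamma_0$ be the corresponding parameters. Suppose
$|u-u_0|<n^{-M}$ with $M\ge4$, and put $L=n^{M-2}$. Define
$$\lambda=n(s,t)-(n-pm,\ n-qm)=(m-nu)(p,q).$$
Recentering by $\lambda$ subtracts $2n$ from $K$.

\begin{lemma}
\label{agree}
Use the vertex offset, or the vertex offset plus or minus $\lambda$. For
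$|x|\le20L$, each rounding in $g_k(x)$ has the same value as for the parameter
$u_0$ and offset $0$, apart from the breaking of ties. Those ties occur only
where $t_0x$ or $\alpha_0x$ is an integer.
\end{lemma}

\startproof
The arguments of the roundings differ from the rational ones by $O(n^{-2})$.
For $x\in\Z$, the number $s_0x$ has odd denominator $n$. For $x\in\Z+\frac12$,
the number $\gamma_0x=qmx/(n-pm)$ has odd denominator $n-pm$. Both are at least
$1/(2n)$ from a tie. The numbers $t_0x$ and $\alpha_0x=pmx/(n-qm)$ are either
integers or at least $1/n$ from an integer.
\endproof

Consequently, any of these offsets that points in the direction $(p,q)$ is
one-way on $[-20L,20L]$. It also meets the hypotheses on doors in Lemma
\ref{lowdoor}, because $1-t_0$ and $\alpha_0$ are less than $1/100$. If the
offset points in the opposite direction, a time shift and the Crossing Lemma
show that $K$ cannot pass from negative to positive values while the terms stay
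in this range.

\medskip
\noindent
{\bf Proof of Theorem \ref{growth}:}
Suppose $u>u_0$, so that $\lambda$ points opposite to $(p,q)$. Follow the
vertex solution forwards while $|N_r|\le L$. Theorem \ref{wall} gives
$K_r\ge0$. Recentering by $\lambda$ gives $K_r\le2n$.

Now $j_r=(N_{r+1}+\gamma N_r)/\tau+O(1)$. So only $O(nL)$ states satisfy
$|N_r|\le L$ and $|K_r|\le2n$. Hence $|N_r|$ exceeds $L$ at some time
$r=O(nL)$. At the first such time $|z_r|\ge L$, by (\ref{odd}). By Lemma
\ref{pinwheel}, this takes $O(nL^2)$ reflections.

If $u<u_0$, follow the solution backwards. Theorem \ref{wall} gives $K_r\le0$.
After recentering by $-\lambda$, the value of $K$ at time $0$ is positive, so
it was not negative earlier. Thus $-2n\le K_r\le0$, and the same count applies.
\endproof

\subsection{The Roof}

Now suppose $0<u_0-u<n^{-4}$, and take $L=n^2$. Define
$$(D_0,D_1,D_2)=n^2s_0t_0\,(1-\alpha_0\gamma_0,\ 1+\gamma_0,\ 1+\alpha_0).$$
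These are integers between $n^2/2$ and $2n^2$. They solve the homogeneous
recurrence for $u_0$. The products $s_0D_0$, $t_0D_0$, $\alpha_0D_1$ and
$\gamma_0D_2$ are integers too.

\begin{lemma}[Roof]
\label{roof}
Consider a solution with the vertex offset and $N_0+N_1<2D_0$. If $|K_r|\le2n$
for $0\le r\le R$, then $N_r+N_{r+1}\le2D_0$ for $0\le r\le R+1$.
\end{lemma}

\startproof
Subtract $(D_0,D_1,D_2)$ from every triple $(N_r,j_r,i_r)$. In the new
variables, with primes for the next time, let
$$U=N+N';\qquad V=j+j';\qquad W=i+i'.$$
We show that the condition ``$U<0$, or $U=0$ and $V\le0$'' persists. Steps are
short, so $|U'-U|\le1$, and we need only treat $U\in\{-1,0\}$.

The relevant original terms are then within $O(n)$ of the $D_k$, so they are
positive. Since $t>t_0$ and $\alpha<\alpha_0$, each tie in Lemma \ref{agree} is
broken so as to give $g_k$ its smaller value. So the new variables obey the
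recurrence for $u_0$, with offset $0$ and all ties broken downwards. For the
rest of the proof we drop the subscript $0$ from the parameters. Write
$$W=U+c_1;\qquad U'=V+c_2;\qquad V'=W+c_3.$$
As in (\ref{crude}), $|c_1|,|c_2|\le1$. The roundings are monotone, and odd
except at ties. So $c_1\le0$ if $V\le0$, $c_2=0$ if $W=0$, and $c_3\le0$ if
$U'=0$.

Our condition therefore gives $W\le0$, and so $V'\le0$ whenever $U'=0$. It
remains to exclude $U'=1$. This requires $U=V=0$, $c_1=-1$ and $c_2=1$. Then
there is a tie, so $\nu=N+\alpha j$ is an integer, $i=\nu-\frac12$ and
$i'=-\nu-\frac12$. The equations $U=0$ and $c_2=1$ now read
$$[\gamma(\nu-\tfrac12)]=N+j;\qquad [\gamma(\nu+\tfrac12)]=N+j+1.$$
Hence $N+j-\gamma\nu$ is within $\gamma/2$ of $-\frac12$.

Put $y=j+tN$. We have $N+j-\gamma\nu=\tau y$, so $-1<y<0$. Also
$sN=\nu-\alpha y$. Thus $[sN]=\nu$ and $\langle tN\rangle=-j-\frac12$, with no
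tie. Since $N'=-N$,
$$j'=i-[sN]+\langle tN\rangle=-j-1.$$
This contradicts $V=0$.
\endproof

\subsection{Proof of Theorem \ref{return}}

Follow the vertex solution forwards. By Theorem \ref{wall}, $K_r\ge0$. By
(\ref{odd}), the sequence $(-x_{k+3})$ is also a solution with the vertex
offset, and its value of $K$ at time $r$ is $K_{r+1}$. Apply the Roof Lemma to
both solutions. We find that $|N_r+N_{r+1}|\le2D_0$ as long as $K$ has not
previously exceeded $2n$. Only finitely many states satisfy these bounds. The
vertex solution is not periodic, so $K_r$ eventually exceeds $2n$. Up to that
time, the terms involved lie well inside the range of Lemma \ref{agree}.

Recenter by $\lambda$, which points in the direction $(p,q)$. The new solution
starts with $K=-2n$ and reaches $K>0$. So it arrives on the right at some time
$r+1$. By Lemma \ref{height} its height is still $-1$. By Lemma \ref{lowdoor}
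its state at that time is $(0,0)$. Equation (\ref{state}) gives
$$z_{r+1}=b\pm\big(\lambda+0^+(p,q)\big).$$
For either sign, $\pi(z_{r+1})=w(\eta^+)$ with $\eta=m-nu$.
\endproof

\section{Kites}

We finish with the proof of Theorem \ref{kite}. Let $s=t$ be any irrational in
$(\frac12,1)$, so that $\alpha=\gamma$ is an irrational in $(0,1)$. Use type
$a$ and the offset $0^+(1,-1)$. Then
$$g_{3r+1}(x)=[\alpha x];\qquad g_{3r+2}(x)=-[\alpha x].$$
Also $g_{3r}(0)=(-1)^r$, and $g_{3r}(x)=0$ for $x\ne0$.

Start at an even time in the state $(0,j)$. Take $j$ large and put
$i=[\alpha j]$, so that $j-[\alpha i]\ne0$. The recurrence produces
$$0,\quad j,\quad i,\quad j-[\alpha i],\quad i,\quad j,\quad 0,\quad j+1.$$
Two applications of $F$ thus carry the state $(0,j)$ to $(0,j+1)$. So $|z_r|$
is comparable to $r$. By Lemma \ref{pinwheel}, the $k$th point of this
one-sided orbit has norm comparable to $\sqrt k$.

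This one-sided orbit keeps meeting the singular lines, so it is not an orbit in
our sense. However, each of its finite pieces is a limit of pieces of orbits.
If $B$ is a disk about its initial point, we get $\sup_B|T^kz|\ge C\sqrt k$ for
some $C>0$. The matching upper bound was proved in \S2.2.
\endproof

\section*{References}

\noindent
[{\bf B}] P. Boyland, {\it Dual billiards, twist maps and impact oscillators\/},
Nonlinearity {\bf 9} (1996).

\noindent
[{\bf DF}] D. Dolgopyat and B. Fayad, {\it Unbounded orbits for semicircular
outer billiard\/}, Ann. Henri Poincar\'e {\bf 10} (2009).

\noindent
[{\bf G}] D. Genin, {\it Regular and Chaotic Dynamics of Outer Billiards\/},
Ph.D. thesis, Pennsylvania State University (2005).

\noindent
[{\bf GS}] E. Gutkin and N. Sim\'anyi, {\it Dual polygonal billiards and
necklace dynamics\/}, Comm. Math. Phys. {\bf 143} (1992).

\noindent
[{\bf Ko}] R. Ko{\l}odziej, {\it The antibilliard outside a polygon\/},
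Bull. Polish Acad. Sci. Math. {\bf 37} (1989).

\noindent
[{\bf M}] J. Moser, {\it Is the solar system stable?\/}, Math. Intelligencer
{\bf 1} (1978).

\noindent
[{\bf N}] B. H. Neumann, {\it Sharing ham and eggs\/}, Iota, Manchester
University (1959).

\noindent
[{\bf P}] G. Pete, {\it Corner percolation on $\Z^2$ and the square root of
17\/}, Ann. Probab. {\bf 36} (2008).

\noindent
[{\bf S1}] R. E. Schwartz, {\it Unbounded orbits for outer billiards I\/},
J. Mod. Dyn. {\bf 1} (2007).

\noindent
[{\bf S2}] R. E. Schwartz, {\it Outer Billiards on Kites\/}, Annals of Math.
Studies {\bf 171} (2009).

\noindent
[{\bf S3}] R. E. Schwartz, {\it Outer billiards and the pinwheel map\/},
arXiv:1004.3025.

\noindent
[{\bf S4}] R. E. Schwartz, {\it Survey lecture on billiards\/}, Proc. Int.
Cong. Math. 2022, Vol. 4, 2392--2429.

\noindent
[{\bf So}] A. Sorrentino, {\it Unbounded orbits in $C^1$-generic centrally
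symmetric strictly convex outer billiards\/}, arXiv:2610.06418.

\noindent
[{\bf VS}] F. Vivaldi and A. Shaidenko, {\it Global stability of a class of
discontinuous dual billiards\/}, Comm. Math. Phys. {\bf 110} (1987).

\end{document}
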